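\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Universal quadratic forms and class numbers]{Universal quadratic forms and class numbers of real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any $M$ and $\varepsilon>0$ we show that only finitely many real quadratic fields $\Q(\sqrt D)$ of class number $h\leq D^{1/2-\varepsilon}$ admit an $M$-ary universal quadratic form, classical or not. For almost all $D$ we show that such a form needs at least $D^{3/10-\varepsilon}/h^2$ variables.
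\end{abstract}

\maketitle

\section{Introduction}

Four squares suffice to represent every positive integer, but over a real quadratic field $K=\Q(\sqrt D)$ the number of variables needed is poorly understood. A totally positive integral quadratic form, or more generally a quadratic $\OK$-lattice, is \textit{universal} if it represents every totally positive element of $\OK$. Let $m(K)$ be the least rank of a universal lattice, with no condition on the parity of the cross coefficients.

Kala \cite{Ka}, following his work with Blomer on classical forms \cite{BK1}, proved that for each $M$ there are infinitely many $K$ with $m(K)>M$. Some hypothesis on $K$ is needed for this, since $m(K)\leq 8$ for squarefree $D=n^2-1$ by a theorem of Kim \cite{Ki}. Building on Yatsyna's work \cite{Ya1}, Kala and Tinkov\'a \cite{KT} proved that $m(K)\gg\sqrt u$, where $u$ is the largest odd-indexed coefficient in the continued fraction of the usual generator $\omega$ of $\OK$. Kala, Yatsyna, and \.Zmija \cite{KYZ} showed that the fields with $m(K)\leq M$ have density zero; they also state the bound $m(K)\geq D^{1/24-\varepsilon}$ for almost all $D$.

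All these results rest on the \textit{size} of the coefficients, and they say nothing about a long period with small coefficients. Moreover, $\sqrt u$ is at most of order $D^{1/4}$. This order is reached when $K$ has a unit of norm $-1$ (see \cite{Ya1}, and \cite{Ya2} for higher degrees), whereas the general upper bound is $m(K)\ll\sqrt D(\log D)^2$ \cite{BK2}. Lower bounds which add up contributions from the whole period were obtained in \cite{BK2}, but only for diagonal forms.

The aim of this note is to bound $m(K)$ from below in terms of the \textit{length} of the period and of the class number $h$. We denote the discriminant of $K$ by $\Delta$. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If a real quadratic field admits a universal form or lattice of rank $M\geq2$, then the period length of $\omega$ and the regulator are both at most
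$$(\log\Delta)^{CM\log M}.$$
\end{theorem}

This replaces ``infinitely many'' in the theorem of \cite{Ka} by ``all but finitely many'', as soon as the class number is not almost maximal.

\begin{cor}\label{class number}
Let $\varepsilon>0$. If $D$ is large and $h\leq D^{1/2-\varepsilon}$, then
$$m(K)\gg_\varepsilon\frac{\log D}{(\log\log D)^2}.$$
In particular, for each $M$ only finitely many such fields admit an $M$-ary universal form.
\end{cor}

The exponent $1/2$ is optimal, because $h\ll\sqrt D$ for all fields, including those of Kim. For small class numbers we get a power of $D$ which goes beyond the exponent $1/4$.

\begin{theorem}\label{power}
Let $0<\varepsilon\leq1/10$. For all but $O_\varepsilon(X^{1-\varepsilon})$ squarefree $D\leq X$ we have
$$m(K)\geq D^{3/10-\varepsilon}h^{-2}.$$
\end{theorem}

As in \cite{BK1, Ka}, we represent elements of small norm and use the Cauchy-Schwarz inequality to restrict the inner products of the representing vectors. However, we no longer force these inner products to vanish. For Theorem \ref{main} we find many vectors whose inner products depend essentially only on the sum of their positions in the period. Their Gram determinants then satisfy many multiplicative relations, which bounds their number. For Theorem \ref{power} it is enough that the graph of possible non-zero inner products has few triangles, and we count these on average over $D$.

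Both theorems are unconditional, but they fall short of the inequality $m(K)\gg_\varepsilon D^{1/2-\varepsilon}/h$, which would match the upper bound for small $h$ and which we have not been able to prove. Also, although one expects that $h\leq D^\varepsilon$ for almost all $D$ (cf.\ \cite{Ho}), it is not known that $h\leq D^{1/2-\varepsilon}$ infinitely often. The class number disappears from Theorem \ref{power} if one asks for all lattices of rank one to be represented; this is Corollary \ref{unary}.

\section{Universal forms}

Throughout, $D>1$ is squarefree, $x'$ and $N(x)$ are the conjugate and the norm of $x\in K$, and $x\succeq y$ means that $x\geq y$ and $x'\geq y'$. For $x\in\OK$ we put
$$[x]=\frac{x-x'}{\sqrt\Delta}\in\Z.$$
Then $[x]=0$ if and only if $x$ is rational, and $[xy']\neq0$ if and only if $x,y$ are linearly independent over $\Q$.

A \textit{lattice} of rank $M$ is a finitely generated $\OK$-module $L$ spanning a totally positive definite quadratic space $(K^M,Q)$, with $Q(L)\subset\OK$. The bilinear form $B(v,w)=Q(v+w)-Q(v)-Q(w)$ is integral on $L$, and
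\begin{equation}\label{CS}
4Q(v)Q(w)\succeq B(v,w)^2.
\end{equation}

We write a lattice of rank one as a pair $(\alpha,\fa)$, where $\alpha\in K$ is totally positive and $\fa$ is a fractional ideal with $\alpha\fa^2\subset\OK$. It is \textit{represented} by $L$ if $Q(v)=\alpha$ for some $v$ with $\fa v\subset L$. Thus $L$ is universal if it represents all the pairs $(\alpha,\OK)$. We turn a family of pairs $(\alpha_i,\fa_i)$ into a graph by joining $i\neq j$ whenever
\begin{equation}\label{edge}
4\alpha_i\alpha_j\succeq c^2\quad\text{for some }0\neq c\in(\fa_i\fa_j)^{-1}.
\end{equation}

The criterion of \cite{Ka} asks that this graph have no edges. The following one asks much less. Its case $\kappa=0$ is Rosenfeld's theorem on almost orthogonal vectors \cite{Ro}, and the proof is a standard trace argument.

\begin{prop}\label{triangles}
If $L$ represents a family of $n$ pairs in which every edge lies in at most $\kappa$ triangles, then $L$ has rank at least $n/(\kappa+2)$.
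\end{prop}

\begin{proof}
Embed $L$ in Euclidean space $\R^M$ and scale the representing vectors to length $1$. Their Gram matrix is $G=I+E$, and by \eqref{CS} the non-zero entries of $E$ lie on edges. Put $\sigma=\sum E_{ij}^2$. Summing over ordered triangles gives
$$\tr E^3=\sum E_{ij}E_{jk}E_{ki}\leq\sum\frac{E_{ij}^2+E_{jk}^2}2\leq\kappa\sigma.$$
Hence $\tr G=n$, $\tr G^2=n+\sigma$, and $\tr G^3\leq n+(\kappa+3)\sigma$. The eigenvalues of $G$ are non-negative, so $(\tr G^2)^2\leq\tr G\cdot\tr G^3$, which yields $\sigma\leq(\kappa+1)n$. Therefore $M\geq(\tr G)^2/\tr G^2\geq n/(\kappa+2)$.
\end{proof}

For Theorem \ref{main} we need two known facts about inner products, whose short proofs we include. The first is the perceptron argument \cite{No}.

\begin{lemma}\label{rows}
Let $x_i,y_j\in\R^d$ be finitely many vectors of length at most $\rho$, with all $\langle x_i,y_j\rangle\in\Z$. Then the matrix $(\langle x_i,y_j\rangle)$ has at most $(2d+1)^{4\rho^4}$ distinct rows.
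\end{lemma}

\begin{proof}
Choose a set $J$ of at most $d$ columns spanning the column space. A row is determined by its entries in $J$. Fix $i$ and start with $z=0$. While $|\langle x_i-z,y_j\rangle|\geq1/2$ for some $j\in J$, add $\pm y_j/(2\rho^2)$ to $z$, taking the sign of this inner product. Each step decreases $\|x_i-z\|^2$ by at least $1/(4\rho^2)$, so we stop after at most $4\rho^4$ steps. There are at most $(2d+1)^{4\rho^4}$ possibilities for the final $z$, and for $j\in J$ the entry $\langle x_i,y_j\rangle$ is the integer nearest to $\langle z,y_j\rangle$.
\end{proof}

The second one is discussed, in a sharper form, in \cite{AK}.

\begin{lemma}\label{gram}
Let $0<\theta<1$ and $q\geq2$. The Gram matrices of $q$-tuples of vectors of length at most $1$ can be divided into $q^{O_\theta(q)}$ classes so that, within a class, corresponding entries differ by less than $\theta$.
\end{lemma}

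\begin{proof}
Apply the Johnson-Lindenstrauss lemma \cite{JL} to the $q$ vectors and the origin. It gives vectors in $\R^d$, $d=O_\theta(\log q)$, whose inner products differ from the original ones by less than $\theta/4$. They lie in the ball of radius $2$, which has a $\theta/16$-net of size $e^{O_\theta(d)}=q^{O_\theta(1)}$. Moving them to the nearest points of the net changes the inner products by at most $\theta/4$. We classify the matrices by the resulting tuple of net points.
\end{proof}

\section{Continued fractions}

In this section we prove Theorem \ref{main}. All implied constants are absolute, except in the proof of Corollary \ref{class number}.

Let $\omega=(1+\sqrt D)/2$ if $D\equiv1\pmod4$, and $\omega=\sqrt D$ otherwise. Write $\omega=[u_0,\overline{u_1,\dots,u_\ell}]$ with $\ell$ minimal. Let $p_i/q_i$ be the convergents and put $\alpha_i=p_i-q_i\omega'$. Let $\eta>1$ be the fundamental unit and $R=\log\eta$ the regulator.

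We use the following classical facts (see, e.g., \cite[Section 2]{BK2}). We have $\alpha_{i+\ell}=\eta\alpha_i$, and we use this to define $\alpha_i$ for all $i\in\Z$. The elements $\alpha_i$ are positive, their conjugates alternate in sign, and $\alpha_{i+1}-\alpha_{i-1}$ is a positive integer multiple of $\alpha_i$. So $\alpha_i$ increases and $|\alpha_i'|$ decreases, in both cases by a factor of at least $2$ in two steps. Finally, $\alpha_i,\alpha_{i+1}$ is a $\Z$-basis of $\OK$, so that
\begin{equation}\label{basis}
\alpha_{i+1}|\alpha_i'|+\alpha_i|\alpha_{i+1}'|=\sqrt\Delta.
\end{equation}
In particular $\alpha_{i+1}/\alpha_i\leq\alpha_{i+1}|\alpha_i'|\leq\sqrt\Delta$, whence
\begin{equation}\label{regulator}
R\leq\ell\log\Delta.
\end{equation}

For $x\in K$ and $t\in\R$ put
$$|x|_t=\Delta^{-1/4}\max\left(e^{-t}|x|,\ e^t|x'|\right).$$
Let us call $t$ \textit{balanced} if $\OK$ contains two $\Q$-linearly independent elements with $|x|_t\leq34$.

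\begin{lemma}\label{positions}
a) There is a set $S\subset\Z\cap[0,R]$ with $|S|\geq\ell/4$ such that for each $s\in S$ there are totally positive, $\Q$-linearly independent $\beta_s,\gamma_s\in\OK$ with $|\beta_s|_s,|\gamma_s|_s\leq17$.

b) If $t$ is balanced, then $|x|_t\geq1/68$ for all non-zero $x\in\OK$.

c) There are $O(\ell)$ balanced numbers in $\frac12\Z\cap[0,R]$.
\end{lemma}

\begin{proof}
Put $\tau_i=\frac12\log(\alpha_{i+1}/|\alpha_i'|)$. This sequence is increasing, $\tau_{i+\ell}=\tau_i+R$, and $\tau_{i+2}\geq\tau_i+\log2$. Thus an interval of length $1$ contains at most four of its terms. By \eqref{basis} we have $|\alpha_i|_{\tau_i}\leq1$ and $|\alpha_{i+1}|_{\tau_i}\leq1$.

a) Let $S=\{\lfloor\tau_i\rfloor:0\leq\tau_i<R\}$. The map $x\mapsto\Delta^{-1/4}(e^{-\tau_i}x,e^{\tau_i}x')$ sends $\OK$ to a plane lattice with a basis in $[-1,1]^2$. This lattice has a point within distance $1$, in the maximum norm, of any point of the plane. For $s=\lfloor\tau_i\rfloor$ let $\beta_s,\gamma_s$ correspond to such points near $(2,5)$ and $(5,2)$. They are totally positive and independent, and $|\beta_s|_s,|\gamma_s|_s\leq6e<17$.

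b) There is $y\in\OK$ with $|y|_t\leq34$ which is independent of $x$. Then $1\leq|[xy']|\leq2|x|_t|y|_t$.

c) If $\tau_{i-1}\leq t\leq\tau_i$, then $|\alpha_i|_t\leq\max(e^{\tau_{i-1}-t},e^{t-\tau_i})$. By b), a balanced $t$ therefore lies within $\log68$ of some $\tau_j$.
\end{proof}

Now let $L$ be a universal lattice of rank $M\geq2$. For $s\in S$ choose $v_s,w_s\in L$ with $Q(v_s)=\beta_s$ and $Q(w_s)=\gamma_s$. The two real embeddings of $K$ give maps $v\mapsto v^+$ and $v\mapsto v^-$ from $L$ to $\R^M$ with
$$B(v,w)=\langle v^+,w^+\rangle,\qquad B(v,w)'=\langle v^-,w^-\rangle.$$

The inner product $B(v_s,v_t)$ has few possible values provided that $(s+t)/2$ is balanced. The purpose of the second vector $w_s$ is to guarantee this.

\begin{prop}\label{clique}
There is $A\subset S$ with $|A|\geq\ell M^{-O(1)}$ such that $(s+t)/2$ is balanced for all $s,t\in A$.
\end{prop}

\begin{proof}
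Consider the integer matrix $I_{st}=[B(v_s,v_t)B(w_s,w_t)']$, where $s,t\in S$. We have $I_{st}=\langle x_s,y_t\rangle$ for the vectors
$$x_s=\Delta^{-1/4}(v_s^+\otimes w_s^-,\ v_s^-\otimes w_s^+),\qquad y_s=\Delta^{-1/4}(v_s^+\otimes w_s^-,\ -v_s^-\otimes w_s^+)$$
in $\R^{2M^2}$. Their squared length is $4(\beta_s\gamma_s'+\beta_s'\gamma_s)/\sqrt\Delta\leq8\cdot17^2$. By Lemma \ref{rows} the matrix has $M^{O(1)}$ distinct rows. Let $A$ be the set of indices of the most frequent row.

For $s,t\in A$ we have $I_{st}=I_{tt}=4[\beta_t\gamma_t']\neq0$. Hence $B(v_s,v_t)$ and $B(w_s,w_t)$ are linearly independent over $\Q$. By \eqref{CS}, both satisfy $|x|_{(s+t)/2}\leq34$.
\end{proof}

We shall need the Balog-Szemer\'edi-Gowers theorem and the weak polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners, and Tao. The idea of applying results of this kind to exponents in prime factorizations comes from Chang's work on sums and products \cite{Ch}.

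\begin{theorem}\label{additive}
Let $\mathcal A\subset\Z^d$ be a finite non-empty set and let $T\geq2$.

a) \cite[Theorem 2.31]{TV} If $x_1+x_2=x_3+x_4$ has at least $|\mathcal A|^3/T$ solutions in $\mathcal A$, then there is $\mathcal B\subset\mathcal A$ with $|\mathcal B|\geq T^{-O(1)}|\mathcal A|$ and $|\mathcal B+\mathcal B|\leq T^{O(1)}|\mathcal B|$.

b) \cite[Theorem 1.3]{GGMT} If $|\mathcal A+\mathcal A|\leq T|\mathcal A|$, then some affine subspace of dimension $O(\log T)$ contains at least $T^{-O(1)}|\mathcal A|$ points of $\mathcal A$.

The implied constants do not depend on $d$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{regulator} it suffices to bound $\ell$. Since $\ell\ll\Delta$ and $\log\Delta>1.6$, we can assume that $M\leq\log\Delta$. Let $A$ be the set from Proposition \ref{clique}.

a) \textit{Many bases.} Suppose that a proper $K$-subspace of the span of $\{v_s:s\in A\}$ contains $v_s$ for more than $(1-1/M)|A|$ indices $s\in A$. Then we replace $A$ by the set of these indices. This can happen at most $M-1$ times, so $|A|$ drops by a factor of at most $e$ in total. Let $n$ be the final size of $A$, let $V$ be the final span, and let $k=\dim V$.

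Call $\bs=(s_1,\dots,s_k)\in A^k$ a \textit{basis} if $v_{s_1},\dots,v_{s_k}$ is a basis of $V$. Choosing the entries one by one, we find at least $(n/M)^k$ bases. By Lemma \ref{positions}c) and Ruzsa's triangle inequality,
$$|A+A|\ll\ell\leq M^{O(1)}n,\qquad|A-A|\leq|A+A|^2/n\leq M^{O(1)}n.$$

b) \textit{Equal inner products.} The vectors
$$f_s^\pm=(34\Delta^{1/4})^{-1/2}e^{\mp s/2}v_s^\pm$$
have length at most $1$. The \textit{type} of a pair of bases $(\bs,\bt)$ consists of the differences $s_i-s_1$ and $t_j-t_1$, together with the classes of the two Gram matrices of $(f_{s_1}^\pm,\dots,f_{s_k}^\pm,f_{t_1}^\pm,\dots,f_{t_k}^\pm)$ in Lemma \ref{gram}, where we take $\theta=1/(34\cdot68)$. There are at most $M^{O(M)}n^{2k-2}$ types. So there is a set $\Gamma$ of pairs of one type, and a number $2\leq T\leq M^{O(M)}$, such that
\begin{equation}\label{popular}
|\Gamma|\geq n^2/T,\qquad|A+A|\leq Tn.
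\end{equation}
A pair in $\Gamma$ is determined by $(s_1,t_1)$.

Take two pairs in $\Gamma$ with the same value of $s_1+t_1$. For all $i,j$ they have the same midpoint $u=(s_i+t_j)/2$, and $u$ is balanced. By the choice of $\theta$, their two values of $B(v_{s_i},v_{t_j})$ differ by some $x\in\OK$ with $|x|_u<1/68$. Lemma \ref{positions}b) gives $x=0$. Thus on $\Gamma$ the matrix $(B(v_{s_i},v_{t_j}))$ depends only on $s_1+t_1$.

c) \textit{Determinants.} For a basis $\bs$, the determinant $G(\bs)=\det(B(v_{s_i},v_{s_j}))$ is a totally positive element of $\OK$. As $\bs$ and $\bt$ give bases of the same space,
$$G(\bs)G(\bt)=\det\left(B(v_{s_i},v_{t_j})\right)^2.$$
By b), this product depends only on $s_1+t_1$ for $(\bs,\bt)\in\Gamma$.

Put $H=(34\Delta^{1/4})^M$ and $\sigma(\bs)=s_1+\dots+s_k$. Hadamard's inequality gives $G(\bs)\leq He^{\sigma(\bs)}$ and $G(\bs)'\leq He^{-\sigma(\bs)}$. Since $N(G(\bs))\geq1$, we get
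\begin{equation}\label{size}
N(G(\bs))\leq H^2,\qquad|\log G(\bs)-\sigma(\bs)|\leq\log H.
\end{equation}

d) \textit{Counting.} To each basis attach the integer vector
$$\Phi(\bs)=\left(s_1,(\ord_\fp G(\bs))_\fp\right),$$
where $\fp$ runs over the prime ideals dividing at least one of the determinants. Let $\mathcal A$ consist of all $\Phi(\bs)$ and $\Phi(\bt)$ with $(\bs,\bt)\in\Gamma$. By \eqref{popular} and c), we have $n/T\leq|\mathcal A|\leq2n$, and there are at least $n^2/T$ pairs in $\mathcal A^2$ whose sums take at most $Tn$ values. By the Cauchy-Schwarz inequality, $x_1+x_2=x_3+x_4$ has at least $n^3/T^3$ solutions in $\mathcal A$. By Theorem \ref{additive}, at least $T^{-O(1)}n$ points of $\mathcal A$ lie in an affine subspace of dimension $O(\log T)$.

For these points, the ideal $G(\bs)\OK$ is determined by its valuations at $O(\log T)$ fixed primes. Each valuation is $O(\log H)$ by \eqref{size}, so at most $(\log H)^{O(\log T)}$ ideals occur.

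Each ideal comes from $O((\log H)^2)$ points of $\mathcal A$. Indeed, the bases occurring in $\Gamma$ are translates of two fixed tuples. If $\bs$ and its translate by $a$ give the same ideal, then the quotient of their determinants is some $\eta^j$, and $|ka-jR|\leq2\log H$ by \eqref{size}. As $|a|\leq R$, $R\gg1$, and $k\leq\log H$, there are $O(\log H)$ choices for $j$, and then $O(\log H)$ choices for $a$.

Altogether $n\leq T^{O(1)}(\log H)^{O(\log T)}$. Since $\log T\ll M\log M$, $\log H\ll(\log\Delta)^2$, and $\ell\leq M^{O(1)}n$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class number}]
By the class number formula and Siegel's theorem, $hR\gg_\varepsilon D^{1/2-\varepsilon/2}$. Hence $R\gg_\varepsilon D^{\varepsilon/2}$. Theorem \ref{main} with $M=m(K)+1$ gives $M\log M\gg_\varepsilon\log D/\log\log D$ for large $D$.
\end{proof}

\section{The construction}

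We now construct large families to which Proposition \ref{triangles} applies. Implied constants may depend on $\varepsilon$, and in formulas with three indices $\{i,j,k\}=\{1,2,3\}$. The triangles will be counted by the following lemma.

\begin{lemma}\label{count}
Let $Y\geq1$ and $Z\geq Y^2$. Consider the tuples of non-zero integers $(a_i,b_i,m_i,n_i)_{1\leq i\leq3}$ with $|a_i|,|b_i|\leq Y$ and $|m_i|,|n_i|\leq4Z$ such that, for some $W\in\Q$,
\begin{equation}\label{system}
a_ja_kn_i-b_jb_km_i=Wa_i\qquad(i=1,2,3).
\end{equation}
The number of these tuples is $O(YZ^{4+\varepsilon})$.
\end{lemma}

\begin{proof}
If $W=0$, then there are $O(Y^3Z^3)=O(YZ^4)$ choices of the $a_i,n_i$. By the divisor bound, each leaves $O(Z^\varepsilon)$ choices of the $b_i,m_i$.

Assume that $W\neq0$. Fix the $a_i,b_i$ and put
$$a=|a_1a_2a_3|,\quad b=|b_1b_2b_3|,\quad d_i=\gcd(a_ja_k,b_jb_k),\quad\mu_i=\max(|a_ja_k|,|b_jb_k|).$$
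Since $\mu_i\leq Z$, for given $W$ the $i$th equation has $O(Zd_i/\mu_i)$ solutions $(m_i,n_i)$.

Define the positive rational number $\lambda$ by $\lambda\Z=\bigcap_i(d_i/a_i)\Z$. Then $W$ is a non-zero integer multiple of $\lambda$. Also $|W|\leq8Z\mu_i/|a_i|$ for every $i$, and so $|W|\leq8Z(\mu_1\mu_2\mu_3/a)^{1/3}$. Now $\mu_1\mu_2\mu_3\geq\max(a,b)^2\geq a^{1/2}b^{3/2}$ and $a\leq Y^3$. Hence the number of solutions with these $a_i,b_i$ is
$$\ll\frac{Z^4d_1d_2d_3}{\lambda(\mu_1\mu_2\mu_3)^{2/3}a^{1/3}}\leq YZ^4f,\qquad\text{where }f=\frac{d_1d_2d_3}{\lambda ab}.$$

For a prime $p$ let $x=\ord_pa$, $y=\ord_pb$, and $\delta=\ord_p(d_1d_2d_3)$. We have $\delta\leq2\min(x,y)$ and $\ord_p\lambda=\max_i\ord_p(d_i/a_i)\geq(\delta-x)/3$. Therefore
$$\ord_pf\leq\frac43\min(x,y)-\frac23x-y\leq-\frac{x+y}6.$$
As $\ord_pf$ is an integer, the sum of $f$ over all $a_i,b_i$ is at most
$$2^6\prod_{p\leq Y}\Bigl(1+\sum_{r\geq1}(r+1)^5p^{-\lceil r/6\rceil}\Bigr)=2^6\prod_{p\leq Y}\left(1+O(1/p)\right)\ll Z^\varepsilon.\qedhere$$
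\end{proof}

Fix $0<\varepsilon\leq1/10$, let $X$ be large, and let $X<D\leq2X$. Put
$$P=X^{3/20-\varepsilon/4},\qquad Z=4P^2,\qquad Y=16Z^2/\sqrt X=256X^{1/10-\varepsilon}.$$
Then $1\leq Y<P$, and so $Y^2<Z$.

Call a family of pairs $(\alpha_i,\fa_i)$ \textit{admissible} if
\begin{enumerate}
\item each $\fn_i=\alpha_i\fa_i^2$ is a product of two prime ideals lying above two distinct split primes in $(P,2P]$, and
\item the norms $n_i=N(\fn_i)$ are pairwise distinct.
\end{enumerate}
In such a family $Z/4<n_i\leq Z$, and the product of two different $n_i$ is never a square.

\begin{prop}\label{admissible}
Let an admissible family $\mathcal F_D$ be given for each squarefree $D\in(X,2X]$. For all but $O(X^{1-\varepsilon})$ of these $D$, every lattice representing all members of $\mathcal F_D$ has rank $\gg|\mathcal F_D|^{3/2}Z^{-1/2}$.
\end{prop}

\begin{proof}
For each edge fix one element $c$ as in \eqref{edge}. Consider a triangle with vertices $1,2,3$, and let $c_i$ belong to the edge $\{j,k\}$. Put $\nu_i=N(\fa_i)$ and
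$$\fc_i=c_i\fa_j\fa_k,\qquad m_i=N(c_i)\nu_j\nu_k,$$
$$z_i=\alpha_ic_ic_j'c_k'\,\nu_i^2\nu_j\nu_k,\qquad w_i=\alpha_j\alpha_kc_i'^{\,2}\,\nu_j^2\nu_k^2.$$
The ideal $\fc_i$ is integral and has norm $|m_i|$. The element $z_i$ generates $\fn_i\fc_i\fc_j'\fc_k'$ and $w_i$ generates $\fn_j\fn_k\fc_i'^{\,2}$, so both lie in $\OK$. Directly from the definitions,
\begin{equation}\label{products}
z_jz_k=m_jm_kw_i,\qquad N(z_i)=n_im_1m_2m_3,\qquad N(w_i)=n_jn_km_i^2.
\end{equation}
By \eqref{edge} we have
$$|m_i|\leq4Z,\qquad|z_i|,|z_i'|\leq8Z^2,\qquad|w_i|,|w_i'|\leq4Z^2.$$
Thus the integers $a_i=[z_i]$ and $b_i=[w_i]$ are at most $Y$ in absolute value. Moreover $b_i\neq0$, because $N(w_i)$ is not a square. Call the triangle \textit{degenerate} if $a_1a_2a_3=0$.

a) \textit{Each edge lies in $O(1)$ degenerate triangles.} Number the vertices so that $a_1=0$, i.e., $z_1\in\Z$. Let $\fp$ be a prime factor of $\fn_1$, of norm $p$. Then $\fp'$ divides $z_1$ but not $\fn_1$, so it divides $\fc_1\fc_2'\fc_3'$. If $\fp'\mid\fc_2'$, then $p\mid w_2$ and hence $p\mid b_2$, which contradicts $0<|b_2|<P$. The same applies to $\fc_3'$. Therefore $\fc_1=\fn_1'\mathfrak b$ for an integral ideal $\mathfrak b$, whose norm is at most $16$.

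If the given edge is $\{2,3\}$, this leaves at most $16$ values of $n_1$, and each determines the vertex $1$. Otherwise we can assume that the edge is $\{1,2\}$. Then there are $O(1)$ possibilities for $\fc_1$, and we claim that $\fc_1$ determines the vertex $3$. Take a second triangle on this edge with the same $\fc_1$, and mark its data by a tilde. The element $x=w_1\tilde w_1'/(n_2m_1^2)$ generates $\fn_3\tilde\fn_3'$, and both its conjugates are $O(Z)$, because $|m_1|\geq n_1>Z/4$. Since $Z=o(\sqrt\Delta)$, we get $[x]=0$. So $n_3\tilde n_3=x^2$, and the two triangles coincide.

b) \textit{There are few non-degenerate triangles.} For such a triangle put $y_i=(z_i+z_i')/a_i$, so that $z_i=a_i(y_i+\sqrt\Delta)/2$. The first two relations in \eqref{products} give
\begin{equation}\label{y}
y_j+y_k=\frac{2b_im_jm_k}{a_ja_k},\qquad y_i^2-\Delta=\frac{4n_im_1m_2m_3}{a_i^2}.
\end{equation}
Insert these into the identity $y_1^2-y_2^2=(y_1+y_2)\left((y_1+y_3)-(y_2+y_3)\right)$ and divide by $4m_1m_2m_3$. We obtain
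$$\frac{n_1}{a_1^2}-\frac{n_2}{a_2^2}=\frac{b_3}{a_1a_2a_3}\left(\frac{b_2m_1}{a_1}-\frac{b_1m_2}{a_2}\right).$$
This says that $(a_ja_kn_i-b_jb_km_i)/a_i$ takes the same value for $i=1$ and $i=2$. By symmetry, \eqref{system} holds.

The tuple $(a_i,b_i,m_i,n_i)$ determines the $y_i$, and then $\Delta$, by \eqref{y}. The norms $n_i$ then determine the triangle in $\mathcal F_D$. By Lemma \ref{count}, the number of non-degenerate triangles in all the families together is
$$\ll YZ^{4+\varepsilon}\ll Z^{1+\varepsilon}X^{1-5\varepsilon/2}\ll ZX^{1-\varepsilon}.$$
So with $O(X^{1-\varepsilon})$ exceptions, $\mathcal F_D$ has at most $Z$ of them.

c) \textit{Removing them.} For a non-exceptional $D$ let $n=|\mathcal F_D|\leq Z$. Keep each vertex independently with probability $\rho=(n/2Z)^{1/2}$, and then delete one vertex from each remaining non-degenerate triangle. The expected number of vertices left is at least $\rho n-\rho^3Z=\rho n/2$. Hence some subfamily of size $\gg n^{3/2}Z^{-1/2}$ has only degenerate triangles. By a), Proposition \ref{triangles} applies to it with $\kappa=O(1)$.
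\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
It suffices to treat $X<D\leq2X$. For distinct odd primes $p,q$, the Jacobi symbol modulo $pq$ sums to zero over a period. Therefore
$$\sum_{X<D\leq2X}\biggl(\sum_{P<p\leq2P}\Bigl(\frac Dp\Bigr)\biggr)^2\ll XP+P^4\ll XP.$$
Also, $D$ has $O(1)$ prime factors exceeding $P$. It follows that, apart from $O(X(\log X)^2/P)=O(X^{1-\varepsilon})$ values of $D$, the number $r$ of split primes in $(P,2P]$ satisfies $r\gg P/\log X$. Choose one prime ideal above each of them.

Let $g\leq2h$ be the order of the narrow class group, and assume first that $g\leq r/2$. Then at least $(r^2/g-r)/2\geq r^2/(4g)$ unordered pairs $\fp\neq\fq$ of the chosen ideals lie in the same narrow class. For each of them write $\fp\fq'=\alpha\OK$ with $\alpha$ totally positive. The pairs $(\alpha,\OK)$ form an admissible family $\mathcal F_D$, all of whose members are represented by any universal lattice. For all other $D$ let $\mathcal F_D$ be empty.

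By Proposition \ref{admissible}, with $O(X^{1-\varepsilon})$ further exceptions the rank is
\begin{equation}\label{final}
\gg\frac{Z}{g^2(\log X)^3}.
\end{equation}
If $g>r/2$, then this quantity is bounded, and so \eqref{final} holds trivially. As $Z=4X^{3/10-\varepsilon/2}$, the theorem follows.
\end{proof}

The class number entered only when we required the pairs $(\alpha,\fa)$ to have $\fa=\OK$. Let us instead choose $\fp,\fq$ in the same narrow class modulo squares, so that $\fp\fq'=\alpha\fa^2$ with $\alpha$ totally positive. The argument then gives \eqref{final} for any lattice representing these pairs, with $g$ equal to the number of genera. Since this number is $O(D^{\varepsilon/8})$, we obtain:

\begin{cor}\label{unary}
Let $0<\varepsilon\leq1/10$. For all but $O_\varepsilon(X^{1-\varepsilon})$ squarefree $D\leq X$, a lattice over $\Q(\sqrt D)$ which represents every totally positive integral lattice of rank one, free or not, has rank at least $D^{3/10-\varepsilon}$.
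\end{cor}

\begin{thebibliography}{GGMT}

\bibitem[AK]{AK} N. Alon, B. Klartag, \emph{Optimal compression of approximate inner products and dimension reduction}, Proc. 58th IEEE FOCS (2017), 639--650.

\bibitem[BK1]{BK1} V. Blomer, V. Kala, \emph{Number fields without $n$-ary universal quadratic forms}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 239--252.

\bibitem[BK2]{BK2} V. Blomer, V. Kala, \emph{On the rank of universal quadratic forms over real quadratic fields}, Doc. Math. \textbf{23} (2018), 15--34.

\bibitem[Ch]{Ch} M.-C. Chang, \emph{The Erd\H os-Szemer\'edi problem on sum set and product set}, Ann. of Math. \textbf{157} (2003), 939--957.

\bibitem[GGMT]{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem[Ho]{Ho} C. Hooley, \emph{On the Pellian equation and the class number of indefinite binary quadratic forms}, J. Reine Angew. Math. \textbf{353} (1984), 98--131.

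\bibitem[JL]{JL} W. B. Johnson, J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

\bibitem[Ka]{Ka} V. Kala, \emph{Universal quadratic forms and elements of small norm in real quadratic fields}, Bull. Aust. Math. Soc. \textbf{94} (2016), 7--14.

\bibitem[KT]{KT} V. Kala, M. Tinkov\'a, \emph{Universal quadratic forms, small norms, and traces in families of number fields}, Int. Math. Res. Not. (2023), 7541--7577.

\bibitem[KYZ]{KYZ} V. Kala, P. Yatsyna, B. \.Zmija, \emph{Real quadratic fields with a universal quadratic form of given rank have density zero}, arXiv:2302.12080.

\bibitem[Ki]{Ki} B. M. Kim, \emph{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000), 410--414.

\bibitem[No]{No} A. B. J. Novikoff, \emph{On convergence proofs for perceptrons}, Proc. Sympos. Math. Theory of Automata (New York, 1962), 615--622.

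\bibitem[Ro]{Ro} M. Rosenfeld, \emph{Almost orthogonal lines in $E^d$}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. \textbf{4} (1991), 489--492.

\bibitem[TV]{TV} T. Tao, V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem[Ya1]{Ya1} P. Yatsyna, \emph{A lower bound for the rank of a universal quadratic form with integer coefficients in a totally real number field}, Comment. Math. Helv. \textbf{94} (2019), 221--239.

\bibitem[Ya2]{Ya2} P. Yatsyna, \emph{Universal quadratic forms have unbounded rank in every degree}, arXiv:2611.39917.

\end{thebibliography}

\end{document}
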